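\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Nb}{\overline{\mathcal{N}}}
\newcommand{\Hu}{\mathcal{H}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
\title{Hodge types of non-tautological classes on moduli spaces of curves}
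\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tautological classes have Hodge type $(p,p)$. We show that if $H^i(\M_{g,n})$ has a class of type $(p,q)$ with $p \neq q$, then $9i - 5|p-q| \geq 6g-3$. The range of degrees in which such classes are excluded therefore grows with $|p-q|$, from the stable range $2g/3$ up to $3g/2$. The same bound holds for the pure cohomology of Hurwitz spaces of degree at least $7g/4$. The main step is a form of Harer stability, with symplectic coefficients, whose range depends on the Hodge type.
\end{abstract}
\maketitle

\section{Introduction}

Hodge theory gives a simple test for whether the tautological classes on a moduli space can account for all of its classes. Tautological classes are algebraic, so they have type $(p,p)$, and a class of type $(p,q)$ with $p \neq q$ is never tautological. We call such a class \emph{off-diagonal}, and we call $p-q$ its \emph{level}. Off-diagonal classes also have consequences for Chow rings. For instance, $H^{11,0}(\Mb_{1,11})$ is used to detect the non-tautological cycles of Graber--Pandharipande \cite{GP} and van Zelm \cite{VZ}.

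In \cite{CL}, Canning and Larson ask how far the Chow rings of $\M_g$ and of the Hurwitz spaces $\Hu_{k,g}$ of degree $k$, genus $g$ covers of $\pp^1$ are from being tautological. For $k \leq 5$, away from the covers that factor, they show that there are no other classes in codimension up to about $g/k$. Their model is the Madsen--Weiss theorem, whose analogue for Chow rings is a question of Edidin \cite{Ed}. Their method needs a parametrization of the moduli space, and none exists for $\M_g$ when $g$ is large. For large $g$, the Hodge-theoretic test leads to two questions:
\begin{itemize}
\item \textbf{Question A:} In which degrees can $\M_{g,n}$ have off-diagonal classes of a given level?
\vspace{.1in}
\item \textbf{Question B:} Do some Hodge types stabilize sooner than others as $g$ grows?
\end{itemize}
In this paper, we give a lower bound for Question A by answering Question B affirmatively.

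We first recall what is known about Question A; see \cite{La} for a recent survey.
\begin{enumerate}
\item[(Aa)] (stable range) In degrees up to about $2g/3$, the cohomology of $\M_{g,n}$ is independent of $g$ \cite{H85, Bol, RW} and tautological \cite{MW, Lo}. The slope $2/3$ in this stability theorem is optimal; see \cite{GKRW}.
\item[(Ab)] (small degree) The odd cohomology of $\Mb_{g,n}$ vanishes in degrees at most $9$ \cite{AC, BFP}. Several of the next odd degrees have been studied one at a time \cite{CLP, BIKL}.
\item[(Ac)] (Torelli groups) The rational homology of the Torelli group is an algebraic representation of the symplectic group in degrees at most $g-2$ \cite{Ga}.
\end{enumerate}

Our main theorem applies in degrees up to about $3g/2$, beyond the ranges in (Aa) and (Ac), and it is uniform in the number of marked points.

\begin{thm} \label{main}
Let $g \geq 2$ and $n \geq 0$. An off-diagonal class of level $u$ on $\M_{g,n}$ has degree at least $(2g-1)/3 + 5|u|/9$. Equivalently, for $p \neq q$,
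\[ h^{p,q}\big(H^i(\M_{g,n})\big) = 0 \quad \text{whenever } 9i - 5|p-q| < 6g-3. \]
\end{thm}

For classes of pure weight, we obtain the following.

\begin{thm} \label{pure}
Let $g \geq 2$, and suppose that $p > q$ and $2p + 7q \leq 3g-2$.
\begin{enumerate}
\item For every $n$, the space $H^{p,q}(\Mb_{g,n})$ is spanned by pushforwards from the boundary.
\item For every $k \geq 7g/4$, we have $h^{p,q}(H^{p+q}(\Hu_{k,g})) = 0$.
\end{enumerate}
\end{thm}

\begin{rem}
Let $Z$ be a family of codimension $c$ cycles on $\M_{g,n}$, parametrized by a smooth projective variety $B$. As in Mumford's argument for zero-cycles, a nonzero component of $[Z]$ in $H^{j,0}(B) \otimes H^{2c-j}(\M_{g,n})$ with $j > 0$ would force the very general member of the family to be non-tautological. Theorem \ref{main} shows that this obstruction vanishes when $9c - 7j \leq 3g-2$.
\end{rem}

Both theorems follow from a stability result. Let $\Mod_g$ be the mapping class group of a genus $g$ surface with one boundary circle, and let $\V$ be the first cohomology of the surface. For a partition $\lambda$ with $|\lambda|$ boxes and $\ell(\lambda)$ rows, let $S_\lambda$ be the Schur functor, and set
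\[ \varphi(\lambda) := 6|\lambda| - 3\ell(\lambda). \]
Restriction to a subsurface of genus $g-1$ gives a long exact sequence of mixed Hodge structures
\begin{equation} \label{les}
\cdots \to R^i_g(\lambda) \to H^i(\Mod_g; S_\lambda \V) \xrightarrow{\sigma} H^i(\Mod_{g-1}; S_\lambda \V) \to R^{i+1}_g(\lambda) \to \cdots,
\end{equation}
which we construct in Section \ref{stabsec}.

\begin{thm} \label{stab}
If $R^i_g(\lambda)$ has a class of level $u$, then
\[ 9i + \varphi(\lambda) \geq 6g + 5u. \]
\end{thm}

\begin{rem}
For $\lambda = \varnothing$, dropping the term $5u$ recovers rational Harer stability with its optimal slope. Equality holds for $i = u = 0$ and $S_\lambda = \wedge^{2g}$. The coefficient $5$ cannot be replaced by any number larger than $60/11$, since the cusp form of weight $12$ gives a class of level $11$ in $R^1_1((10))$.
\end{rem}

\begin{rem}
These results give no new information about classes of type $(p,p)$. In particular, they do not answer Edidin's question, and they do not enlarge the range in which algebraic cycles are known to have tautological cohomology class.
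\end{rem}

\subsection*{Sketch of the proof}
The proof of Theorem \ref{stab} has three parts.

\vspace{.1in}
\textit{(1) Compact supports:} By a theorem of Harer, the compactly supported cohomology of $\M_{h,n}$ vanishes below degree $2h-1$. In Proposition \ref{cells}, we deduce that compactly supported classes satisfy the inequality of Theorem \ref{stab}. One borderline case requires Petri's theorem. The argument there is an infinitesimal one, in the spirit of Green and Nori \cite{No}.

\vspace{.1in}
\textit{(2) The core stratification:} We stratify the boundary according to the component containing the marked point. This expresses $R^*_g(\lambda)$ in terms of the groups $R^*_{g'}(\mu)$ with $g' < g$ and the compactly supported cohomology of the remaining components. The idea of combining Harer's vanishing theorem with the boundary stratification comes from Arbarello--Cornalba \cite{AC}, and is developed in \cite{BFP, CLP}.

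\vspace{.1in}
\textit{(3) Costs:} We assign an integer, its cost, to each term in this expression. Terms of cost at least $9$ preserve the inequality in an induction on $g$. The cheaper terms come from irreducible curves with one or two nodes, and we eliminate them one by one. The last of them is handled by a homotopy familiar from proofs of Harer stability \cite{Bol, RW}.

\section{Notation and conventions}
We work over $\cc$, and cohomology has rational coefficients.

\subsection{Levels}
For a mixed Hodge structure $W$ and an integer $u$, put
\[ W_{[u]} := \bigoplus_{p - q = u} \gr_F^p \gr^W_{p+q} W_{\cc}. \]
We say that $W$ \emph{has a class of level $u$} if $W_{[u]} \neq 0$. The functor $W \mapsto W_{[u]}$ is exact and is unchanged by Tate twists. Levels add in tensor products, and $\dim W_{[u]} = \dim W_{[-u]}$.

By a \emph{complex} we mean an object of the bounded derived category of mixed Hodge structures. A complex $K$ is \emph{built from} complexes $K_\alpha$ if it has a finite filtration with graded pieces $K_\alpha$. In that case, $H^i(K)_{[u]} = 0$ whenever all $H^i(K_\alpha)_{[u]}$ vanish.

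\subsection{Schur functors}
Our convention is that $S_{(1^r)} = \wedge^r$. We have $3|\lambda| \leq \varphi(\lambda) \leq 6|\lambda|$. If $\bigotimes_j S_{\mu_j} V_j$ occurs in $S_\lambda(\bigoplus_j V_j)$, then the Littlewood--Richardson rule gives $|\lambda| = \sum |\mu_j|$ and $\ell(\lambda) \leq \sum \ell(\mu_j)$. Hence
\begin{equation} \label{LR}
\varphi(\lambda) \geq \sum_j \varphi(\mu_j).
\end{equation}
If $S_\mu V$ occurs in $S_{\mu_0} V \otimes V^{\otimes y}$, then $\mu$ contains $\mu_0$, so
\begin{equation} \label{pieri}
\varphi(\mu) \leq \varphi(\mu_0) + 6y.
\end{equation}
On any moduli space of smooth curves, $\V$ denotes the weight one variation of Hodge structure with fiber $H^1(C)$.

\subsection{Mixed Hodge modules} \label{mhm}
All sheaves below underlie complexes of mixed Hodge modules \cite{Sa}. We use the six operations, the weight filtration, truncation for the standard $t$-structure, and Verdier specialization. For the extension to stacks, in a form with functorial fibers and cones, see \cite{Tu}.

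Let $\iota: Z \to X$ be a closed embedding of smooth stacks, with normal bundle $\pi: N \to Z$. The specialization functor $\Sp_Z$ is exact and takes complexes on $X$ to monodromic complexes on $N$; see \cite{Ve} and \cite[2.30]{Sa}. There are natural maps
\begin{equation} \label{sp}
\RG(X, \mathcal{F}) \to \RG(N, \Sp_Z \mathcal{F}) \qquad \text{and} \qquad \iota^! \mathcal{F} \cong \pi_! \Sp_Z \mathcal{F}.
\end{equation}
For a monodromic complex on $N$, the direct image under $\pi$ agrees with the restriction to the zero section.

\subsection{The moduli spaces}
We use two theorems about the cohomology of moduli spaces of curves. The first is Harer's computation of the virtual cohomological dimension of the mapping class groups \cite{H86}. By Poincar\'e duality, it says that for every local system $L$ of $\qq$-vector spaces,
\begin{equation} \label{harer}
H^d_c(\M_{h,n}; L) = 0 \quad \text{for } d < \begin{cases} 2h-2+n & \text{if $h \geq 1$ and $n \geq 1$,} \\ 2h-1 & \text{if $h \geq 2$ and $n = 0$.} \end{cases}
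\end{equation}
The second is due to Madsen--Weiss \cite{MW} and Looijenga \cite{Lo}. In a fixed degree and for $g$ large, the cohomology of a fixed fiber power of the universal curve over $\M_g$ is spanned by products of kappa classes, psi classes and diagonals.

By the degeneration of the Leray spectral sequence, $H^d(\M_{h,n}; \V^{\otimes m})$ is a subquotient of $H^{d+m}$ of the $m$th fiber power of the universal curve over $\M_{h,n}$. The same holds with compact supports. In particular, the Hodge types $(p,q)$ of these groups satisfy $0 \leq p, q \leq d+m$ \cite{De}.

\section{Compactly supported cohomology}

The goal of this section is Proposition \ref{cells}. It is the only place where the coefficient $5$ in Theorem \ref{stab} matters. We start with a lemma about canonical curves. For a curve $C$, put $E = H^0(C, \omega_C)$. For $P \in C$, let $v_P \in E^\vee$ be evaluation at $P$, which is well defined up to scale.

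\begin{lem} \label{petri}
Let $C$ be a general curve of genus $h \geq 5$, let $P_1, \ldots, P_{2h}$ be general points of $C$, and write $v_a = v_{P_a}$. Suppose that $\alpha_1, \ldots, \alpha_{2h} \in E^\vee$ and that the tensor
\[ \tau = \sum_a \alpha_a \otimes v_a \otimes v_a \]
is symmetric. Then each $\alpha_a$ is a multiple of $v_a$.
\end{lem}
\begin{proof}
We first show that, for a general line bundle $L$ of degree at least $h+1$, the multiplication map
\begin{equation} \label{mult}
E \otimes H^0(L) \to H^0(\omega_C \otimes L)
\end{equation}
is surjective. Such an $L$ is nonspecial and base point free. In degree $h+1$, the base point free pencil trick identifies the kernel with $H^0(\omega_C \otimes L^{-1}) = 0$, and both sides have dimension $2h$. In higher degree, let $P$ be a general point. By induction, the image contains the hyperplane $H^0(\omega_C \otimes L(-P))$. It also contains a section that does not vanish at $P$, so it is everything.

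Now let $I \subset \Sym^\bullet E$ be the ideal of the divisor $D = P_1 + \cdots + P_{2h}$ in the canonical embedding, and let $I_C \subset I$ be the ideal of $C$. By the theorems of Noether and Petri \cite[Chapter III]{ACGH}, $I_C$ is generated by quadrics and $I_j / (I_C)_j = H^0(\omega_C^{\otimes j}(-D))$. The line bundle $\omega_C^{\otimes 2}(-D)$ is general of degree $2h-4 \geq h+1$. Hence \eqref{mult} gives $I_3 = E \cdot I_2$.

View $\tau$ as a functional on $\Sym^3 E$. For $x \in E$ and $Q \in I_2$, its value on $xQ$ is $\sum_a \alpha_a(x) Q(v_a) = 0$. Thus $\tau$ annihilates $I_3$, and so $\tau = \sum_a c_a v_a^{\otimes 3}$ for some scalars $c_a$. Since $2h \leq 3h-3$, the tensors $v_a \otimes v_a$ are linearly independent. It follows that $\alpha_a = c_a v_a$.
\end{proof}

\begin{lem} \label{border}
Let $h \geq 1$, and let $\mu$ be a partition of $m$ with $\ell(\mu) \geq h-1$ and $m \leq h+3$. Then
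\[ F^{2h-1+m} H_c^{2h-1}(\M_{h,1}; S_\mu \V) = 0. \]
\end{lem}
\begin{proof}
Put $d = 2h-1$. Suppose first that $h \leq 4$. A nonzero class would give a nonzero holomorphic $(d+m)$-form on a smooth compactification of the $m$th fiber power of the universal curve over $\M_{h,1}$. This space is birational to $\M_{h,m+1}$, which is unirational for $h \leq 4$ and $m+1 \leq 8$ \cite{Be, CF}. So there is no such form.

Now suppose that $h \geq 5$. By \eqref{harer} and the Leray spectral sequence, we may replace $\M_{h,1}$ by $\M_h$. Since $\ell(\mu) \geq h-1$, the variation $S_\mu \V$ is a summand of
\[ \mathbb{W} = \wedge^{h-1} \V \otimes \V^{\otimes (m-h+1)}, \]
so it suffices to treat $\mathbb{W}$. Let $\mathcal{W}$ be its canonical extension to $\Mb_h$, and let $\partial$ be the boundary. The Hodge filtration on $H_c^*(\M_h; \mathbb{W})$ is computed by the filtered de Rham complex $\Omega^\bullet(\log \partial) \otimes \mathcal{W}(-\partial)$; see \cite[3.11]{Sa}. The piece $F^{d+m}$ of this complex starts in degree $d$. Therefore a nonzero class in $F^{d+m}H_c^d$ is represented by a nonzero closed holomorphic $d$-form with values in $F^m \mathcal{W}$. Because the form is closed, it is annihilated by the Higgs field $\theta = \gr_F \nabla$.

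Evaluate the form at a general curve $C$, where the fiber of $F^m\mathcal{W}$ is $\wedge^{h-1}E \otimes E^{\otimes (m-h+1)}$. The contributions of the different tensor factors to $\theta$ lie in different summands of $\gr_F^{m-1} \mathcal{W}$. After pairing with a suitable functional on $E^{\otimes (m-h+1)}$, we thus obtain a nonzero map
\[ \alpha: \wedge^d H^1(C, T_C) \to \wedge^{h-1} E \cong E^\vee \qquad \text{with} \qquad \theta \wedge \alpha = 0. \]

Let $\xi_P \in H^1(C, T_C)$ be the Schiffer variation at $P$. Suitably scaled, it acts on $E$ by $x \mapsto v_P(x) v_P$. Under the identification $\wedge^{h-2} E \cong \wedge^2 E^\vee$, it therefore sends $\beta \in E^\vee \cong \wedge^{h-1}E$ to $(v_P \wedge \beta) \otimes v_P$, up to an overall sign. Choose $d+1 = 2h$ general points $P_a$, and put
\[ \alpha_a = (-1)^a \alpha(\xi_{P_1} \wedge \cdots \wedge \widehat{\xi_{P_a}} \wedge \cdots \wedge \xi_{P_{2h}}). \]
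The equation $\theta \wedge \alpha = 0$ gives $\sum_a (v_a \wedge \alpha_a) \otimes v_a = 0$. So $\sum_a \alpha_a \otimes v_a \otimes v_a$ is symmetric in its first two factors, and hence in all three. By Lemma \ref{petri}, $\alpha_1$ is a multiple of $v_{P_1}$. But $\alpha_1$ does not depend on $P_1$, so $\alpha_1 = 0$. The Schiffer variations at general points span $H^1(C, T_C)$, so $\alpha = 0$. This is a contradiction.
\end{proof}

\begin{prop} \label{cells}
Let $n \geq 1$ and $2h-2+n > 0$. If $H_c^d(\M_{h,n}; S_\mu \V)$ has a class of level $u$, then
\[ 9d + \varphi(\mu) \geq 6h + 5u. \]
\end{prop}
\begin{proof}
If $h = 0$, then $\mu = \varnothing$ and $u = 0$, and there is nothing to prove. Assume that $h \geq 1$. Put $m = |\mu|$, $r = \ell(\mu)$ and $\eta = d + m - u$. Then $\eta \geq 0$, and
\begin{equation} \label{sum}
9d + \varphi(\mu) - 6h - 5u = 4(d - 2h + 1) + (m - r) + 2(h - r) + 5\eta - 4.
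\end{equation}
We have $m \geq r$, and $d \geq 2h-1$ by \eqref{harer}.

Suppose that $r > h$. The variation $S_\mu \V$ is a summand of $\wedge^r \V \otimes \V^{\otimes (m-r)}$, and $\wedge^r \V$ is a Tate twist of $\wedge^{2h-r} \V$. Hence $\eta \geq 2(r-h)$, and \eqref{sum} is at least $8(r-h) - 4 > 0$.

Suppose that $r \leq h$. Then the first four summands on the right of \eqref{sum} are nonnegative. The total can be negative only if $d = 2h-1$, $\eta = 0$, $r \geq h-1$ and $m \leq h+3$. In that case $n = 1$ by \eqref{harer}, and the class has type $(d+m, 0)$. Lemma \ref{border} rules this out.
\end{proof}

\section{Curves with a tangent vector}

For $g \geq 1$, let $\Nb_g$ be the stack of triples $(C, x, v)$ with $(C,x) \in \Mb_{g,1}$ and $v \in T_xC$. It is the total space of a line bundle on $\Mb_{g,1}$. Let $j: \N_g \to \Nb_g$ be the inclusion of the locus where $C$ is smooth and $v \neq 0$. Then $\N_g$ is a classifying space for $\Mod_g$, and its complement is a divisor with normal crossings. We let $\N_0 = \Nb_0$ be a point, with $\V = 0$, and we let $\N_{-1} = \Nb_{-1}$ be empty.

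The sheaf $j_! S_\lambda \V$ is monodromic and vanishes on the zero section. By Section \ref{mhm},
\begin{equation} \label{acyclic}
\RG(\Nb_g, j_! S_\lambda \V) = 0 \qquad \text{for } g \geq 1.
\end{equation}
In this section we turn \eqref{acyclic} into a recursion for the groups $R_g^*(\lambda)$.

\subsection{The core stratification}
If $v \neq 0$, the \emph{core} of $(C,x,v)$ is the normalization of the component of $C$ containing $x$. If $v = 0$, we attach a copy of $\pp^1$ to $C$ at $x$ and call this $\pp^1$ the core. In both cases, the curve is recovered from its core by identifying $a$ pairs of points and attaching $b$ connected stable curves. Suppose that the $\nu$th of these has arithmetic genus $h_\nu$ and meets the core in $n_\nu \geq 1$ points. The \emph{type} of the curve is
\[ T = \big(a; \{(h_1, n_1), \ldots, (h_b, n_b)\}\big). \]
We associate three numbers to a type:
\[ e = a + \sum_\nu n_\nu, \qquad n = 2a + \sum_\nu n_\nu, \qquad \gamma = a + \sum_\nu (h_\nu + n_\nu - 1). \]
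Here $e$ is the number of nodes meeting the core, $n$ is the number of their branches on the core, and $g - \gamma$ is the genus of the core. The empty type corresponds to $\N_g$, and all other types have $\gamma \geq 1$.

Let $\N_{g'}(n) \to \N_{g'}$ parametrize $n$ distinct ordered points of $C \smallsetminus \{x\}$. When $g' = 0$, we mean points of $\mathbb{A}^1$ up to translation. The curves of type $T$ form a smooth locally closed substack of codimension $e$,
\[ \iota_T: \St_{g,T} = \Big[ \Big(\N_{g-\gamma}(n) \times \prod_\nu \Mb_{h_\nu, n_\nu}\Big) \Big/ G_T \Big] \longrightarrow \Nb_g, \]
where $G_T$ is the finite group of relabelings. For example, the zero section is the stratum of type $(0; \{(g,1)\})$. When the core degenerates, $\dim \N_{g-\gamma}(n)$ drops. Filtering by this dimension shows that $\RG(\Nb_g, j_! S_\lambda \V)$ is built from the complexes
\[ K_{g,T}(\lambda) := \RG(\St_{g,T}, \iota_T^! j_! S_\lambda \V). \]
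The open stratum gives the quotient $K_{g,\varnothing}(\lambda) = \RG(\N_g, S_\lambda \V)$.

\subsection{Stabilization} \label{stabsec}
Fix a smooth genus one curve $D$ with two distinct points and a nonzero tangent vector at each. For $g \geq 2$, we glue $D$ along its first point, and use its second point and vector as $(x,v)$. This defines a closed embedding of $Z = \Mb_{g-1,1}$ in $\Nb_g$. The smoothing parameter of the new node exhibits the normal bundle of $Z$ as an affine space bundle over $\Nb_{g-1}$.

Near a point of $Z$ there are coordinates in which $Z$ and all branches of the boundary are coordinate subspaces. For sheaves that are locally constant on the coordinate strata, $\Sp_Z$ is therefore locally the identity. In particular, it commutes with $j_!$ and with local cohomology along the strata. The stratum $\St_{g,T}$ specializes to the preimage of $\St_{g-1,T}$, which is empty if $\gamma = g$. The variation $\V$ specializes to $\V \oplus H^1(D)$.

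Composing the first map in \eqref{sp} with the projection $S_\lambda(\V \oplus H^1(D)) \to S_\lambda \V$, we obtain a filtered map
\[ \sigma: \RG(\Nb_g, j_! S_\lambda \V) \to \RG(\Nb_{g-1}, j_! S_\lambda \V). \]
For $g = 1$, we define $\sigma$ by restricting to a point of $\N_1$ and applying $S_\lambda$ to $\V \to 0$. Topologically, $\sigma$ is restriction along the map that adds a handle next to $x$. On the open stratum it is the map $\sigma$ of \eqref{les}.

\begin{definition}
Let $R_{g,T}(\lambda)$ be the fiber of $\sigma: K_{g,T}(\lambda) \to K_{g-1,T}(\lambda)$. We write $R_g(\lambda)$ for $R_{g,\varnothing}(\lambda)$, and $R^i_g(\lambda)$ for its $i$th cohomology group.
\end{definition}

\begin{lem} \label{recursion}
Suppose that $g \geq 2$, or that $g = 1$ and $\lambda \neq \varnothing$. Then $R_g^i(\lambda) \cong H^{i+1}(B)$ for a complex $B$ built from the $R_{g,T}(\lambda)$ with $T \neq \varnothing$.
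\end{lem}
\begin{proof}
The source and target of the filtered map $\sigma$ are both zero, by \eqref{acyclic} and because $S_\lambda(0) = 0$ for $\lambda \neq \varnothing$. Hence so is its fiber. Let $B$ be the part of the fiber supported on the boundary. The quotient is $R_g(\lambda)$, and the connecting map is the required isomorphism.
\end{proof}

\subsection{The contribution of a stratum}

\begin{prop} \label{terms}
The complex $R_{g,T}(\lambda)$ is built from complexes
\begin{equation} \label{term}
R_{g-\gamma}(\mu) \otimes W[-t].
\end{equation}
For each of them there are integers $s, y, z, d_1, \ldots, d_b \geq 0$ and partitions $\mu_1, \ldots, \mu_b$ such that
\begin{enumerate}
\item $t = e + y + z + \sum_\nu d_\nu$;
\item $\varphi(\lambda) - \varphi(\mu) \geq 3s - 6y + \sum_\nu \varphi(\mu_\nu)$;
\item $W$ is a summand of a sum of Tate twists of $\bigotimes_\nu H_c^{d_\nu}(\M_{h_\nu, n_\nu}; S_{\mu_\nu} \V)$.
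\end{enumerate}
\end{prop}
\begin{proof}
We first filter $K_{g,T}(\lambda)$. We work $G_T$-equivariantly on $\N_{g-\gamma}(n) \times \prod \Mb_{h_\nu,n_\nu}$ and take invariants at the end. Let
\[ \pi: \mathcal{P} \to \N_{g-\gamma}(n) \times \prod_\nu \M_{h_\nu, n_\nu} \]
be the $\Gm^e$-torsor of nonzero first order smoothings of the $e$ nodes. Let $\psi\V$ be the limit variation of mixed Hodge structure on $\mathcal{P}$. By \eqref{sp}, the complex $\iota_T^! j_! S_\lambda \V$ is the extension by zero of $\pi_! S_\lambda(\psi \V)$. We filter in three steps.

\emph{Step 1: the coefficients.} Let $\Delta$ be the dual graph of a curve parametrized by the base of $\pi$. The associated graded of the weight filtration of $\psi \V$ is pulled back from the base, and equals
\[ \V_0 \oplus \V_1 \oplus \cdots \oplus \V_b \oplus L, \qquad \text{where} \quad L = H^1(\Delta) \oplus H_1(\Delta)(-1). \]
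Here $\V_0$ comes from the core and $\V_\nu$ from the $\nu$th attached curve. The graded pieces of $S_\lambda(\psi\V)$ are thus sums of products
\[ S_{\mu_0} \V_0 \otimes S_{\mu_1} \V_1 \otimes \cdots \otimes S_{\mu_b} \V_b \otimes S_\kappa L. \]
The last factor is constant and of level zero. Put $s = |\kappa|$. By \eqref{LR},
\begin{equation} \label{boxes}
\varphi(\lambda) \geq \varphi(\mu_0) + \sum_{\nu \geq 1} \varphi(\mu_\nu) + 3s.
\end{equation}

\emph{Step 2: the torus and the attached curves.} The cohomology sheaves of $\pi_! \qq$ are constant, with total fiber $H_c^*(\Gm)^{\otimes e}$. They have level zero and lie in degrees $e + z'$ with $z' \geq 0$. After filtering by them, the K\"unneth formula splits off the groups $H_c^{d_\nu}(\M_{h_\nu,n_\nu}; S_{\mu_\nu}\V)$. The remaining factor is $\RG(\N_{g-\gamma}(n), S_{\mu_0}\V)$.

\emph{Step 3: the points on the core.} Let $j'$ be the inclusion of $\N_{g-\gamma}(n)$ in the bundle over $\N_{g-\gamma}$ with fiber $(C \smallsetminus \{x\})^n$. (If $g = \gamma$, we first undo the quotient by translations, which does not change cohomology.) We have $R^0j'_*\qq = \qq$, and each $R^{z''} j'_* \qq$ is a sum of Tate twists of constant sheaves on partial diagonals \cite{To}. Each partial diagonal is again a power of $C \smallsetminus \{x\}$, whose cohomology in degree $y$ is a sum of copies of $\V^{\otimes y}$. Filtering by $z''$ and then by $y$ leaves Tate twists of the complexes
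\[ \RG(\N_{g-\gamma}, S_{\mu_0}\V \otimes \V^{\otimes y})[-y-z'']. \]

Now put $z = z' + z''$, decompose into Schur functors, and take $G_T$-invariants. We find that $K_{g,T}(\lambda)$ is built from complexes $\RG(\N_{g-\gamma}, S_\mu \V) \otimes W[-t]$ satisfying (1) and (3). Condition (2) follows from \eqref{boxes} and \eqref{pieri}. The data $\mu$, $W$ and $t$ do not depend on $g$.

It remains to compare genus $g$ with genus $g-1$. We have only used weight filtrations and truncations. Specialization is exact and admits base change maps for direct images, so $\sigma$ respects these filtrations. The map $\sigma$ leaves the nodes and the attached curves alone, and it restricts the $n$ points to the complement of the new handle. On $\V_0$, and on each copy of $H^1(C \smallsetminus \{x\})$, it is the projection $\V \oplus H^1(D) \to \V$. Hence it acts on each graded piece as $\sigma \otimes \mathrm{id}_W$. Taking fibers gives the proposition.
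\end{proof}

\section{Costs and the stable range}

We call a complex of the form \eqref{term} with $W \neq 0$ a \emph{term}. If $w$ is the largest level of a class in $W$, we define the \emph{cost} of the term to be
\[ c := 9t + \varphi(\lambda) - \varphi(\mu) - 6\gamma - 5w. \]
The next lemma explains the definition.

\begin{lem} \label{step}
Assume that Theorem \ref{stab} holds in genus $g - \gamma$. If $H^{i+1}$ of a term of cost at least $9$ has a class of level $u$, then $9i + \varphi(\lambda) \geq 6g + 5u$.
\end{lem}
\begin{proof}
The group $R^{i+1-t}_{g-\gamma}(\mu)$ has a class of level at least $u - w$. Hence
\[ 9(i+1-t) + \varphi(\mu) \geq 6(g-\gamma) + 5(u-w). \]
This says that $9i + \varphi(\lambda) \geq 6g + 5u + (c - 9)$.
\end{proof}

We will show that, with a single exception, all terms can be taken to have cost at least $9$. Let $T_0 = (1; \varnothing)$ be the type of an irreducible curve with one node.

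\subsection{Types other than $T_0$}

\begin{lem} \label{generic}
Every term in Proposition \ref{terms} satisfies
\begin{equation} \label{costbound}
c \geq 3(a + y + s) + 9(b + z).
\end{equation}
If $T$ is neither $\varnothing$ nor $T_0$, then every term has cost at least $9$.
\end{lem}
\begin{proof}
We have $9e - 6\gamma = 3a + \sum_\nu (3n_\nu + 6 - 6h_\nu)$. Write $w = \sum w_\nu$, where $w_\nu$ is the level of a class in $H_c^{d_\nu}(\M_{h_\nu,n_\nu}; S_{\mu_\nu}\V)$. Parts (1) and (2) of Proposition \ref{terms} give
\[ c \geq 3(a + y + s) + 9z + \sum_\nu (3n_\nu + 6) + \sum_\nu \big(9d_\nu + \varphi(\mu_\nu) - 6h_\nu - 5w_\nu\big). \]
The last sum is nonnegative by Proposition \ref{cells}, and $3n_\nu + 6 \geq 9$. This proves \eqref{costbound}.

Suppose that $T \neq \varnothing, T_0$ and $c < 9$. Then $a = 2$ and $b = s = y = z = 0$. Before taking $G_T$-invariants, the corresponding piece is $R_{g-2}(\lambda) \otimes H_c^1(\Gm)^{\otimes 2}[-2]$. Exchanging the two nodes acts on it by $-1$, so it has no invariants.
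\end{proof}

\subsection{Irreducible curves with one node}

For the type $T_0$, we take the filtrations in a different order, so that the cheap terms cancel.

\begin{lem} \label{node}
If $\lambda \neq \varnothing$, then $R_{g,T_0}(\lambda)$ is built from terms of cost at least $9$. If $\lambda = \varnothing$, the same is true of the cone of the map $R_{g-1}(\varnothing)[-1] \to R_{g,T_0}(\varnothing)$ given by pulling back from the moduli of the core.
\end{lem}
\begin{proof}
Let $y_1, y_2$ be the two branches of the node, and let $C$ now denote the core. The group $G_{T_0} = \mathbb{Z}/2$ exchanges $y_1$ and $y_2$. It acts by $-1$ on $L$, and trivially on $\V_0$ and $H_c^*(\Gm)$. By \eqref{costbound}, a term of cost less than $9$ has $z = 0$ and $y + s \leq 1$. The pieces with $(y,s,z) = (0,1,0)$ have no invariants. So we only need to consider $z = s = 0$ and $y \in \{0,1\}$.

Let $\mathbb{A} = W_1 \psi\V$. Its fiber is $H^1(C, \{y_1,y_2\})$, and it sits in an extension
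\[ 0 \to \qq \to \mathbb{A} \to \V \to 0. \]
This extension is pulled back from the universal Jacobian along $(y_1,y_2) \mapsto y_1 - y_2$. It is therefore defined on the whole bundle $\rho$ over $\N_{g-1}$ with fiber $(C \smallsetminus \{x\})^2$. On a fiber of $\rho$, its class in $H^1((C \smallsetminus \{x\})^2) \otimes \V^\vee = (\V \oplus \V) \otimes \V^\vee$ is $(\mathrm{id}, -\mathrm{id})$, up to sign.

We now discard parts of $K_{g,T_0}(\lambda)$ that only produce terms of cost at least $9$. The quotient $S_\lambda(\psi\V)/S_\lambda \mathbb{A}$ produces terms with $s \geq 1$. The group $H_c^2(\Gm)$ and the diagonal $y_1 = y_2$ produce terms with $z \geq 1$. What remains is the invariant part of
\[ \RG(\N_{g-1}, R\rho_* S_\lambda \mathbb{A})[-1]. \]
We filter this by the sheaves $R^y\rho_* S_\lambda \mathbb{A}$, and then by their weight filtrations.

Put $m = |\lambda|$. To find the graded pieces, use the spectral sequence of the weight filtration of $S_\lambda \mathbb{A}$. Its first page consists of the variations
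\[ E(y,s) = H^y\big((C \smallsetminus \{x\})^2\big) \otimes \gr^W_{m-s} S_\lambda \mathbb{A}, \]
and $E(y,s)$ is pure of weight $y + m - s$. The first differential $\delta: E(y,s) \to E(y+1,s+1)$ is cup product with the extension class. The later differentials change the weight, so they vanish.

The $E(y,s)$ are polynomial functors of $\V$, and $\delta$ is a natural transformation of polynomial functors. Hence the cohomology of $\delta$ at $E(y,s)$ is a polynomial functor isomorphic to a summand of $E(y,s)$. As in Proposition \ref{terms}, the map $\sigma$ acts on it through the projection $\V \oplus H^1(D) \to \V$. Thus the new filtration again produces terms of the form \eqref{term}, and they satisfy \eqref{costbound}. It remains to compute the kernel of $\delta$ on $E(0,0)$ and on the invariants of $E(1,0)$. For this we regard $S_\lambda$ as a summand of the $m$th tensor power. Then $\delta$ has one component for each of the $m$ factors, and these components lie in different summands of the target.

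Consider $E(0,0) = S_\lambda \V$. The $l$th component of $\delta$ moves the $l$th tensor factor into $\V \oplus \V$ by $(\mathrm{id}, -\mathrm{id})$, so it is injective. The kernel is therefore zero if $m \geq 1$. If $m = 0$, we obtain the subobject $R_{g-1}(\varnothing)[-1]$ in the statement.

The invariants of $E(1,0)$ are $\V \otimes S_\lambda \V$, with $\V$ embedded diagonally in $\V \oplus \V$. Cup products of degree one classes on $C \smallsetminus \{x\}$ vanish, so for $\xi, \xi' \in \V$ we have
\[ (\mathrm{pr}_1^*\xi + \mathrm{pr}_2^*\xi) \cup (\mathrm{pr}_1^*\xi' - \mathrm{pr}_2^*\xi') = -(\xi \otimes \xi' + \xi' \otimes \xi). \]
Hence a tensor in $\V \otimes \V^{\otimes m}$ is killed by $\delta$ exactly when it changes sign under each transposition of the first factor with another one. These transpositions generate the symmetric group, so such a tensor lies in $\wedge^{m+1}\V$. The kernel is thus zero unless $\lambda = (1^m)$. In that case it gives the term $R_{g-1}((1^{m+1}))[-2]$, whose cost is
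\[ 18 + 3m - 3(m+1) - 6 = 9. \qedhere \]
\end{proof}

We now deal with the one exceptional term. Write the surface of genus $g \geq 2$ as a boundary connected sum of $g$ one-holed tori, so that $\Mod_{g'} \subset \Mod_g$ is supported on the first $g'$ of them. Let $\beta$ be a mapping class that is supported on the sum of the last two tori and exchanges them. It commutes with $\Mod_{g-2}$.

\begin{lem} \label{null}
The inclusion of pairs $(\beta \Mod_{g-1} \beta^{-1}, \Mod_{g-2}) \to (\Mod_g, \Mod_{g-1})$ induces zero on rational homology.
\end{lem}
\begin{proof}
Let $\zeta$ be a chain in the bar complex of $\beta \Mod_{g-1} \beta^{-1}$ whose boundary lies in the bar complex of $\Mod_{g-2}$. The standard homotopy $P$ between conjugation by $\beta^{-1}$ and the identity satisfies
\[ \partial P \zeta + P \partial \zeta = \beta^{-1} \zeta \beta - \zeta. \]
The chain $\beta^{-1}\zeta\beta$ lies in the bar complex of $\Mod_{g-1}$. So $\zeta$ is homologous to $-P\partial\zeta$ relative to $\Mod_{g-1}$. On chains that commute with $\beta$, the homotopy $P$ is the product with the one-cycle $[\beta]$, up to sign. Therefore the class of $P \partial \zeta$ is the image of $\pm[\beta] \times [\partial\zeta]$ under $\Mod_2 \times \Mod_{g-2} \to \Mod_g$. This vanishes because $H_1(\Mod_2; \qq) = 0$.
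\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
We use induction on $g$, for all $\lambda$ at once. The complex $R_0(\lambda)$ is $\qq$ in degree $0$ if $\lambda = \varnothing$, and is zero otherwise. The space $\N_1$ is the complement of a cuspidal cubic in the affine plane, so $R_1(\varnothing)$ is $\qq(-1)$ in degree $1$. The inequality holds in these cases. In all other cases Lemma \ref{recursion} applies.

Suppose that $9i + \varphi(\lambda) < 6g + 5u$. We must show that $R_g^i(\lambda)_{[u]} = 0$. By Lemma \ref{step}, a term of cost at least $9$ has no class of level $u$ in degree $i+1$. If $\lambda \neq \varnothing$, we are done by Lemmas \ref{recursion}, \ref{generic} and \ref{node}.

Now let $\lambda = \varnothing$, so that $g \geq 2$. The stratum of type $T_0$ is open in the boundary, so $R_{g,T_0}(\varnothing)$ is a quotient of the complex $B$ of Lemma \ref{recursion}. By Lemma \ref{generic}, the map
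\begin{equation} \label{res}
R_g^i(\varnothing) \to H^{i+1}(R_{g,T_0}(\varnothing))
\end{equation}
is injective in level $u$. Topologically, \eqref{res} is the restriction to punctured tubular neighborhoods of the strata $\St_{g,T_0}$ and $\St_{g-1,T_0}$. These are classifying spaces for the stabilizers $U \subset \Mod_g$ and $U' \subset \Mod_{g-1}$ of a nonseparating simple closed curve, which we may take in the $(g-1)$st torus. So \eqref{res} is the restriction
\[ H^i(\Mod_g, \Mod_{g-1}) \to H^i(U, U'). \]

Cutting along the curve and filling in two discs gives a map of pairs
\[ f: (U, U') \to (\Mod_{g-1}, \Mod_{g-2}), \]
which corresponds to passing to the core. By Lemma \ref{node}, every class of level $u$ in $H^i(U,U')$ is in the image of $f^*$. The pair $(\beta \Mod_{g-1}\beta^{-1}, \Mod_{g-2})$ is supported away from the $(g-1)$st torus, so it is contained in $(U,U')$, and $f$ restricts to an isomorphism on it. Hence a class in the image of $f^*$ vanishes as soon as its restriction to this pair does. By Lemma \ref{null}, this applies to every class coming from $H^i(\Mod_g, \Mod_{g-1})$. So \eqref{res} is both injective and zero in level $u$, and $R_g^i(\varnothing)_{[u]} = 0$.
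\end{proof}

\subsection{Off-diagonal classes}

\begin{prop} \label{twisted}
Let $g \geq 2$ and $u \neq 0$, and suppose that $9(i+m) - 5|u| < 6g - 3$. Then
\[ H^i(\M_{g,1}; \V^{\otimes m})_{[u]} = 0 \qquad \text{and} \qquad H^i(\M_g; \V^{\otimes m})_{[u]} = 0. \]
\end{prop}
\begin{proof}
We may assume that $u > 0$. Let $\lambda$ be a partition of $m$. For every $g' > g$, we have
\[ 9(i+1) + \varphi(\lambda) \leq 9(i+m) + 9 < 6g' + 5u. \]
By Theorem \ref{stab} and \eqref{les}, the map $H^i(\N_{g'}; S_\lambda \V) \to H^i(\N_{g'-1}; S_\lambda\V)$ is surjective in level $u$. For $g'$ large, its source has only classes of level zero. This follows from the theorem of Madsen--Weiss and Looijenga and the Gysin sequence of the $\Gm$-torsor $\N_{g'} \to \M_{g',1}$. We conclude that $H^i(\N_g; \V^{\otimes m})_{[u]} = 0$.

The Gysin sequence
\[ H^{i-2}(\M_{g,1}; \V^{\otimes m})(-1) \to H^i(\M_{g,1}; \V^{\otimes m}) \to H^i(\N_g; \V^{\otimes m}) \]
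now gives the first claim, by induction on $i$. The second follows because pullback along the smooth projective map $\M_{g,1} \to \M_g$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $n = 0$ is contained in Proposition \ref{twisted}. For $n \geq 1$, apply Step 3 of the proof of Proposition \ref{terms} to $\M_{g,n} \to \M_{g,1}$. It shows that $\RG(\M_{g,n}, \qq)$ is built from Tate twists of the complexes $\RG(\M_{g,1}, \V^{\otimes y})[-y-z]$ with $y, z \geq 0$. In degree $i$, these contribute $H^{i-y-z}(\M_{g,1}; \V^{\otimes y})$. By Proposition \ref{twisted}, this group has no class of level $p-q$ when $p \neq q$ and $9i - 5|p-q| < 6g-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
We may assume that $q \geq 0$. Put $i = p+q$. Then
\[ 9i - 5(p-q) = 4p + 14q < 6g - 3. \]

(1) By Theorem \ref{main}, $H^{p,q}(\Mb_{g,n})$ restricts to zero on $\M_{g,n}$. The kernel of this restriction is the image of the pushforward from the normalization of the boundary \cite[8.2.8]{De}.

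(2) The stack $\Hu_{k,g}$ is smooth of dimension $2g+2k-5$, and it parametrizes curves with a base point free pencil of degree $k$. We first bound the locus where the line bundle $L$ of the pencil is special. Fix a curve and an integer $r \geq 1$. By Martens' theorem \cite[Chapter IV]{ACGH}, applied to $\omega_C \otimes L^{-1}$, the line bundles with $h^1(L) = r$ form a family of dimension at most $2g-2-k-2(r-1)$. Each has a family of pencils of dimension $2(k-g-1+r)$. The sum of these numbers is $k-2$, so the special locus has codimension at least $k-g$ in $\Hu_{k,g}$. Since $i < 3g/2 \leq 2(k-g)$, removing this locus is injective on $H^i$.

What remains is open in a Grassmann fibration $\mathcal{G}$ over an open substack $\mathcal{U}$ of the universal Picard variety $\Pic^k \to \M_g$. Restriction to an open substack of a smooth stack is surjective on the pure part $W_jH^j$ for every $j$. We apply this to the open inclusions into $\mathcal{G}$ and into $\Pic^k$, and we use the Leray spectral sequence of $\mathcal{G} \to \mathcal{U}$. It follows that a class of type $(p,q)$ in $H^i(\Hu_{k,g})$ gives a class of level $p-q$ in $H^{i'}(\Pic^k)$ for some $i' \leq i$. The latter group has a filtration whose graded pieces are the $H^{i'-m}(\M_g; \wedge^m \V)$. By Proposition \ref{twisted}, these have no such class.
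\end{proof}

\section{Conclusion and remaining questions}
We have shown that the part of level $u$ of the cohomology of $\M_{g,n}$ is stable in degrees up to about $2g/3 + 5|u|/9$. The level entered the estimates only through Proposition \ref{cells}, since everything else that the boundary contributes has level zero. As a result, any improvement of the coefficient $5$ in that proposition gives the same improvement in Theorems \ref{main} and \ref{stab}. We do not claim that the range in Theorem \ref{main} is optimal.

The classes of level zero need a different idea. They really do fail to stabilize at slope $2/3$, because relations among the kappa classes appear there. A stability theorem therefore cannot show that they are tautological in a range of larger slope. It would be interesting to know whether all of $W_iH^i(\M_g)$ is tautological for $i < 2g-2$. The bielliptic locus in $\M_{12}$ \cite{VZ} shows that this bound could not be raised to include $i = 2g-2$.

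\end{document}
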